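\documentclass[12pt]{amsart}
\usepackage{amsmath,amssymb}
\newcommand{\Q}{\mathbf{Q}}
\newcommand{\R}{\mathbf{R}}
\newcommand{\A}{\mathbf{A}}
\newcommand{\vp}{\varphi}
\newcommand{\la}{\langle}
\newcommand{\ran}{\rangle}
\newcommand{\cV}{\mathcal{V}}
\newcommand{\cN}{\mathcal{N}}
\newcommand{\cM}{\mathcal{M}}
\newcommand{\cC}{\mathcal{C}}
\newcommand{\cB}{\mathcal{B}}
\newcommand{\bm}{\mathbf{m}}
\newcommand{\bt}{\mathbf{t}}
\newcommand{\bv}{\mathbf{v}}
\newcommand{\bo}{\overline{\omega}}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\pr}{pr}
\DeclareMathOperator{\End}{End}
\DeclareMathOperator{\re}{Re}
\DeclareMathOperator{\im}{Im}
\newtheorem{lemma}{Lemma}[section]
\newtheorem{proposition}[lemma]{Proposition}
\newtheorem*{theorem}{Theorem}
\numberwithin{equation}{section}

\begin{document}
\title[The fourth moment on the sphere]{The fourth moment of Hecke
eigenfunctions on the sphere}
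\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
B\"ocherer, Sarnak and Schulze-Pillot conjectured that the moments of
Hecke eigenfunctions on the two dimensional sphere tend to those of the
Gaussian as the degree grows, and proved this for the third moment. We
prove their conjecture for the fourth moment. The result is
unconditional, holds for the full sequence of eigenfunctions, and allows
an arbitrary continuous weight. In particular the $L^4$-norms of these
eigenfunctions are bounded. The proof combines a bound for the
concentration of the microlocal lift at every scale with the
equidistribution of this lift, both of which are established here.
\end{abstract}
\maketitle

\section{Introduction}

On a compact surface with chaotic geodesic flow, the random wave model
of Berry \cite{berry} predicts that a Laplace eigenfunction of large
eigenvalue has approximately Gaussian moments. On the round sphere this
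fails for general eigenfunctions: the fourth moment of an
$L^2$-normalized spherical harmonic of degree $\nu$ can have size
$\nu^{1/2}$, see \cite{sogge}. B\"ocherer, Sarnak and Schulze-Pillot
\cite{bss} proposed that the prediction is restored if one chooses the
eigenfunctions arithmetically.

Their setting is the following. Let $D$ be a definite quaternion algebra
over $\Q$ of class number one, with discriminant $N\in\{2,3,5,7,13\}$,
reduced norm $n(\cdot)$ and maximal order $R$. For $N=2$ these are the
Hamilton quaternions and the Hurwitz order. The group
$D_\infty^\times/\R^\times=SO(3)$ acts on $S^2$, and for $(n,N)=1$ we put
\begin{equation}\label{hecke}
T_n=\frac{1}{|R^\times|\sqrt n}\sum_{\alpha\in R,\ n(\alpha)=n}\alpha .
\end{equation}
Let $dx$ be the invariant probability measure on $S^2$ and $H_\nu$ the
space of spherical harmonics of degree $\nu$. A \emph{Hecke
eigenfunction} is a real, $R^\times$-invariant $\psi\in H_\nu$ with
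$\int\psi^2dx=1$ and $T_n\psi=\lambda_\psi(n)\psi$ for all $(n,N)=1$.
In this normalization the two conjectures of \cite{bss} read as follows.

\medskip\noindent
{\bf Conjecture 1.} {\it The measures $\psi^2dx$ converge weakly to $dx$
as $\nu\to\infty$.}

\medskip\noindent
{\bf Conjecture 2.} {\it For each integer $q\ge0$ the integral
$\int\psi^qdx$ tends, as $\nu\to\infty$, to the $q$-th moment $c_q$ of
the standard Gaussian.}

\medskip
In \cite{bss} the triple product formula is used to prove Conjecture 2
for $q=3$ and to reduce Conjecture 1 to a subconvexity hypothesis. Wang
and Zhang \cite{wz} have since shown that the third moment of
every normalized spherical harmonic is $O(\nu^{-1/6})$, so that $q=4$ is
the first case of Conjecture 2 in which arithmetic is needed. Conjecture
1 was proved along a subsequence of density one by Brooks, Le Masson and
Lindenstrauss \cite{bll}, and refinements under the Lindel\"of hypothesis
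are given by Sanchez Garza \cite{sg}. Nelson \cite{nelson} explains why
the method of Holowinsky and Soundararajan \cite{hs} does not carry over
to division algebras.

In this paper we settle the case $q=4$.

\begin{theorem}
Let $\psi$ run through Hecke eigenfunctions of degree $\nu\to\infty$.
Then
$$\int_{S^2}\psi^4\,dx\longrightarrow3 .$$
More generally, $\int f\psi^qdx\to c_q\int f\,dx$ for every continuous
function $f$ on $S^2$ and $0\le q\le4$.
\end{theorem}

The weighted statement for $q=2$ is Conjecture 1. It is needed for the
case $q=4$, and we prove it along the way.

The central object is the microlocal lift $\mu_\psi$, a probability
measure on the sphere of oriented great circles. The fourth moment is
governed by the integral of $1/|x\times y|$ against
$\mu_\psi\times\mu_\psi$, in keeping with the known relation between
$L^4$-norms and concentration on geodesics \cite{bs}. To control the
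singularity we show that $\mu_\psi\times\mu_\psi$ gives mass
$O(r^{1+\delta})$ to the pairs at distance at most $r$, with no loss in
$\nu$. Here we use the amplifier of Iwaniec and Sarnak \cite{is}; the use
of Hecke operators to bound the mass of small sets uniformly in the
eigenvalue goes back to Bourgain and Lindenstrauss \cite{bl}.

To identify the limit we show that $\mu_\psi$ equidistributes. The Hecke
equations at the primes $p\le z$ confine the values of $\psi$ on a
certain finite set of Hecke translates to a subspace of relative
dimension about $1/\log z$. This saving is modelled on Holowinsky's
sieve \cite{hol}, but we exploit it through matrix inequalities instead
of Fourier expansions. The deep arithmetic inputs in both steps are
Deligne's bound and a zero density estimate. No triple product
$L$-function is used.

For Hecke--Maass forms on the modular surface, the Gaussian fourth moment
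was obtained by Buttcane and Khan \cite{bk} under the Lindel\"of
hypothesis, Ki \cite{ki} proved that the $L^4$-norm grows more slowly
than any power of the eigenvalue, and the recent preprint \cite{rw} gives
the asymptotic formula unconditionally, also with the help of Hecke
amplification. We do not use these results.

\section{Nonconcentration}\label{noncon}

We begin with notation and some standard facts. Implied constants may
depend on $N$ and on an arbitrarily small $\epsilon>0$, but never on an
eigenfunction. Distances on $S^2$ are chordal, so a cap of radius $r$ has
measure $r^2/4$. The Legendre polynomials satisfy
\begin{equation}\label{legendre}
P_\ell(t)\ge1-\tfrac12\ell(\ell+1)(1-t),\quad\text{so}\quad
P_\ell(x\cdot y)\ge\tfrac12\ \text{ if }\ \ell|x-y|\le1 .
\end{equation}

Formula (\ref{hecke}) defines selfadjoint operators in every unitary
representation of $SO(3)$. They vanish on the orthogonal complement of
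the $R^\times$-invariant vectors and satisfy
$T_mT_n=\sum_{d\mid(m,n)}T_{mn/d^2}$. Hence
\begin{equation}\label{half}
\max(|\lambda_\psi(p)|,|\lambda_\psi(p^2)|)\ge\tfrac12 .
\end{equation}
We fix an orthonormal basis $\cB$ of the $R^\times$-invariant functions
in $L^2(S^2)$ consisting of Hecke eigenfunctions.

An element $\vp\in\cB$ of degree $\ell\ge1$ corresponds to a newform of
level $N$ and weight $2\ell+2$ \cite{jl}, so $|\lambda_\vp(p)|\le2$
\cite{deligne}. Let $L_1(s,\vp)$ and $L_2(s,\vp)$ be its standard and
symmetric square $L$-functions, without the Euler factor at $N$. Their
Dirichlet coefficients are the eigenvalues of
$$T_n^{(1)}=T_n,\qquad T_n^{(2)}=\sum_{d^2\mid n}T_{n^2/d^4}.$$
Since $N$ is prime, these newforms are not dihedral and no two are twists
of each other. So for each $j=1,2$ the $L_j(s,\vp)$ belong to distinct
cuspidal representations of $GL_{j+1}$ \cite{gj,ram}, of analytic
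conductor $\asymp\ell^2$. They are entire, and the functional equation
gives
\begin{equation}\label{fe}
|L_j(s,\vp)|\ll\ell^{1-2\re s}(1+|s|)^3|L_j(1-s,\vp)|
\qquad(-\tfrac14\le\re s\le\tfrac12).
\end{equation}
We fix a nonnegative $W\in C_c^\infty(0,\infty)$ with $W\ge1$ on $[1,4]$.

\begin{lemma}\label{density}
For every $\eta>0$ there is $\sigma\in(0,\frac18)$ with the following
property. If $V\ge2$, then all but $O(V^\eta)$ of the $\vp\in\cB$ with
degree in $[1,V]$ satisfy
$$L_j(s,\vp)\ll V^\epsilon,\qquad \frac{L_j'}{L_j}(s,\vp)\ll\log V$$
for $j=1,2$, $\re s\ge1-\sigma$ and $|\im s|\le V$. The constants may
depend on $\eta$.
\end{lemma}

\begin{proof}
By Thorner and Zaman \cite[Theorem 1.2]{tz}, the cuspidal $L$-functions
of $GL_n$ over $\Q$ with analytic conductor at most $Q$ have altogether
$O_n((QT)^{C_n(1-\beta)})$ zeros with $\re s>\beta$, $|\im s|\le T$. If
$\sigma$ is small, then apart from $O(V^\eta)$ exceptions $L_1L_2$ has
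therefore no zero in $\re s>1-4\sigma$, $|\im s|\le V+2$. For $|t|\le V$
the convexity bound and the Borel--Carath\'eodory theorem give
$\log L_j\ll\log V$ on the disc $|s-2-it|\le1+3\sigma$. Cauchy's estimate
yields the second bound. As $\log L_j\ll1$ for $\re s\ge\frac32$, the
three circles theorem gives $\log L_j\ll(\log V)^a$ with $a<1$ on
$|s-2-it|\le1+\sigma$, which yields the first.
\end{proof}

We define the microlocal lift by means of spin coherent states, as in
\cite{lieb}. On $H_\nu$ put
$J=(J_1,J_2,J_3)=-i(\nu+1)^{-1}x\times\nabla$. For $x\in S^2$ let $e_x$
be a unit eigenvector of $x\cdot J$ for its largest eigenvalue
$\nu/(\nu+1)$. One has
\begin{equation}\label{overlap}
|\la e_x,e_y\ran|^2=\Bigl(\frac{1+x\cdot y}2\Bigr)^{2\nu}.
\end{equation}
Fix a pole $x_0$ and regard functions of $x\in S^2$ as functions on
$SO(3)$ through $x=gx_0$. The map
$\cV\phi(g)=\sqrt{2\nu+1}\,\la\phi,ge_{x_0}\ran$ is an equivariant
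isometry $H_\nu\to L^2(SO(3))$. For a unit vector $\phi$ we put
$$h_\phi(x)=(2\nu+1)|\la\phi,e_x\ran|^2=|\cV\phi|^2,\qquad
\mu_\phi=h_\phi\,dx .$$
This is a probability measure, invariant under $x\mapsto-x$ if $\phi$ is
real.

\begin{proposition}\label{energy}
There is $\delta>0$ such that for all Hecke eigenfunctions $\psi$ and all
$r>0$
$$\cC(r):=(\mu_\psi\times\mu_\psi)\{(x,y):|x-y|\le r\}\ll r^{1+\delta}.$$
\end{proposition}

\begin{proof}
Write $\mu=\mu_\psi$. We may assume that $L=1/r$ is large. Divide $S^2$
into the Voronoi cells of a maximal $r/2$-separated set. They have
diameter at most $r$ and measure $\asymp r^2$, and
\begin{equation}\label{cells}
\cC(r)\asymp\sum_{\text{cells }C}\mu(C)^2 .
\end{equation}
Let $\sigma$ correspond to $\eta=\frac1{16}$ in Lemma \ref{density}. We
claim that a union $E$ of $I\le L^{9/8}$ cells satisfies
\begin{equation}\label{claim}
\mu(E)\ll(I/L)^{1/2}L^{-\sigma/4+\epsilon}.
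\end{equation}
Granting this, the $I$-th largest mass of a cell is
$\ll(IL)^{-1/2}L^{-\sigma/4+\epsilon}$ for $I\le L^{9/8}$, and each of
the remaining masses is at most $L^{-9/8}$. Hence
$\cC(r)\ll L^{-1-\sigma/2+\epsilon}+L^{-9/8}$, and we can take
$\delta=\sigma/3$.

To prove (\ref{claim}), put $M=L^{3/2-\sigma/4}I^{-1/2}$. By (\ref{half})
there are $j\in\{1,2\}$ and a set $\mathcal A$ of $\gg M^{1/2}/\log M$
primes in $[M^{1/2},2M^{1/2}]$ on which
$|\lambda_\psi(p^j)|\ge\frac12$. Let $u=1_Eh_\psi^{1/2}$. With suitable
signs,
\begin{equation}\label{amplify}
\tfrac12|\mathcal A|\,\mu(E)\le
\Bigl\la\cV\psi,\sum_{p\in\mathcal A}\pm T_{p^j}(1_E\cV\psi)\Bigr\ran
\le\Bigl\|\sum_{p\in\mathcal A}T_{p^j}u\Bigr\|_2 .
\end{equation}

Next we replace $u$ by a polynomial. Put
$u_\rho(x)=r^{-1}(\int_{|y-x|\le\rho}u^2dy)^{1/2}$. Cauchy--Schwarz on
each cap gives $\la gu,u\ran\le4\la gu_r,u_r\ran$ for all $g\in SO(3)$.
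Let $v$ be the convolution of $u_{2r}$ with the kernel
$$([L]+1)^{-2}\Bigl(\sum_{\ell\le L}(2\ell+1)P_\ell(x\cdot y)\Bigr)^2 .$$
This kernel is nonnegative, has integral $1$, and is at least $L^2/4$ for
$|x-y|\le r$ by (\ref{legendre}). For such $x,y$ we have
$u_{2r}(y)\ge u_r(x)$, so $u_r\le16v$. The square of the right side of
(\ref{amplify}) is a nonnegative combination of terms $\la gu,u\ran$.
We may therefore replace $u$ by $v$ and add further nonnegative terms,
which gives
\begin{equation}\label{expand}
|\mathcal A|^2\mu(E)^2\ll\sum_{p\in\mathcal A}\|T_{p^j}v\|_2^2+
\sum_{(n,N)=1}W(n/M)\la T_n^{(j)}v,v\ran .
\end{equation}

The function $v$ has degree at most $2L$, and $\|v\|_2^2\le\mu(E)$. The
support $E'$ of $u_{2r}$ has measure $\ll IL^{-2}$, and
$|\la v,\vp\ran|^2\le\mu(E)\int_{E'}\vp^2dx$ for $\vp\in\cB$. By Sogge's
bound $\|\vp\|_4\ll L^{1/8}$ for degrees up to $2L$ \cite{sogge}, we get
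\begin{equation}\label{coeff}
|\la v,1\ran|^2\ll\mu(E)IL^{-2},\qquad
|\la v,\vp\ran|^2\ll\mu(E)L^{-3/16}.
\end{equation}

Expand the right side of (\ref{expand}) in the basis $\cB$. The constant
function contributes $\ll\mu(E)M^{2+\epsilon}IL^{-2}$. The other
$\vp$ contribute $\ll\mu(E)M^{1/2}$ to the first sum. In the second sum,
$|\la v,\vp\ran|^2$ is multiplied by
$$\frac1{2\pi i}\int_{(2)}\widetilde W(s)M^sL_j(s,\vp)\,ds ,$$
where $\widetilde W$ is the Mellin transform. Moving to $\re s=-\epsilon$
and using (\ref{fe}), we see that this is always $\ll L^{1+2\epsilon}$.
By (\ref{coeff}), the $O(L^{1/16})$ exceptions of Lemma \ref{density}
with $V=2L$ thus contribute $\ll\mu(E)L^{7/8+2\epsilon}$. For the
remaining $\vp$ we move to $\re s=\sigma$ and obtain the bound
$M^\sigma L^{1-2\sigma+\epsilon}\le L^{1-\sigma/2+\epsilon}$; the range
$|\im s|>V$ is negligible by the decay of $\widetilde W$. Altogether
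$$\mu(E)\ll L^\epsilon\bigl(M^{-1/2}+MIL^{-2}+M^{-1}L^{1-\sigma/2}\bigr),$$
and our choice of $M$ gives (\ref{claim}).
\end{proof}

We now relate $\mu_\psi$ to the decomposition
$H_\nu\otimes H_\nu\cong\bigoplus_{\ell=0}^{2\nu}H_\ell$, whose
projections we denote by $\pr_\ell$. From here on $\nu\ge1$. Since $H_1$
occurs once in $\End H_\nu$, the operator $\cV^*x_a\cV$ is a multiple of
$J_a$, with a factor independent of $a$. Testing on $e_{x_0}$ with
(\ref{overlap}) shows that the factor is $1$. As
$\sum J_a^2=\nu/(\nu+1)$, it follows that
$\sum_a(x_a\cV-\cV J_a)^*(x_a\cV-\cV J_a)=(\nu+1)^{-1}$, and so
\begin{equation}\label{symbol}
\|x_a\cV-\cV J_a\|\le\nu^{-1/2}.
\end{equation}
Put $J'=J\otimes1$, $J''=1\otimes J$ and $\bt=J'\cdot J''$. Then $\bt$
acts on the component $H_\ell$ by the scalar $t_\ell$ given by
\begin{equation}\label{tl}
1+t_\ell=\frac{\ell(\ell+1)+2\nu+2}{2(\nu+1)^2},\qquad
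1-t_\ell=\frac{(2\nu+1-\ell)(2\nu+2+\ell)}{2(\nu+1)^2}.
\end{equation}

\begin{lemma}\label{angles}
There are probability measures $\kappa_\ell$ on $[-1,1]$, of mean
$t_\ell$ and variance at most $36/\nu$, such that for unit vectors
$\phi,\phi'\in H_\nu$ the distribution of $x\cdot y$ under
$\mu_\phi\times\mu_{\phi'}$ is
$\sum_\ell\|\pr_\ell(\phi\otimes\phi')\|^2\kappa_\ell$. If $\phi,\phi'$
are rotations of a Hecke eigenfunction, then
\begin{equation}\label{atom}
\|\pr_\ell(\phi\otimes\phi')\|\ll\nu^{-\delta/8}\qquad(0\le\ell\le2\nu).
\end{equation}
\end{lemma}

\begin{proof}
For continuous $f$ the operator
$(\cV\otimes\cV)^*f(x\cdot y)(\cV\otimes\cV)$ commutes with rotations. It
therefore acts on $H_\ell$ by a scalar $\int f\,d\kappa_\ell$, and this
defines $\kappa_\ell$. For $f(t)=t$ the operator is $\bt$. By
(\ref{symbol}) we have
$\|(x\cdot y)(\cV\otimes\cV)-(\cV\otimes\cV)\bt\|\le6\nu^{-1/2}$, which
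bounds the variance.

Let $r=\nu^{-1/2}$. Chebyshev's inequality gives
$$\|\pr_\ell(\phi\otimes\phi')\|^2\le
2\sup_y\mu_\phi\{x:|x\cdot y-t_\ell|\le9r\}.$$
The cells of diameter at most $r$ which meet this band lie in a band of
measure $O(r)$, so there are $O(1/r)$ of them. By Cauchy--Schwarz,
(\ref{cells}) and Proposition \ref{energy}, their total mass is
$\ll r^{\delta/2}$.
\end{proof}

\section{Equidistribution}\label{equi}

Our next goal is to show that $\mu_\psi$ converges weakly to $dx$. We
attach to $\psi$ two states $\omega$ and $\bo$ on an algebra of matrix
valued functions. A bias in $\mu_\psi$ will produce a projection $P$ for
which $\omega(P)$ is bounded below and $\bo(P)$ is very small. We then
show that no such projection exists.

Let $X=D^\times\A^\times\backslash D_\A^\times$ with its invariant
probability measure, and let $K=\prod K_p$ with $K_p=R_p^\times$. In this
section unspecified integrals are over $X$. As the class number is one,
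an $R^\times$-invariant vector $v$ in a representation of $SO(3)$ defines
a vector valued function on $X$ by $\tilde v(\alpha gk)=g^{-1}v$ for
$\alpha\in D^\times$, $g\in D_\infty^\times$, $k\in K$.

For $p\nmid N$ the quotient $D_p^\times/\Q_p^\times K_p$ is a
$(p+1)$-regular tree with base vertex $o$. If $f$ is right
$K_p$-invariant, then $f(xy)$ is defined for each vertex $y$. Let
$\cM_pf(x)$ be the mean of $f(xy)$ over the neighbours $y$ of $o$. The
operators $T_p=(p+1)p^{-1/2}\cM_p$ and $T_{p^2}=T_p^2-1$ have nonnegative
kernels and agree with (\ref{hecke}) on the functions $\tilde v$.

Call $f\in L^2(X)$ \emph{admissible} if it is invariant under an open
subgroup $K'=\prod K_p'$ of $K$ with $n(K')=\widehat{\mathbf Z}^\times$.
Such an $f$ is orthogonal to all nontrivial characters $\chi\circ n$. By
\cite{jl,deligne} we therefore have:
\begin{itemize}
\item[(R)] If $f$ is admissible, $\int f=0$, $p\nmid N$ and $K_p'=K_p$,
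then the spectral measure of $f$ for $T_p$ is supported on $[-2,2]$.
\end{itemize}
Suppose in addition that $|f|\le2$ and that $f$ is $\Lambda$-Lipschitz,
by which we always mean Lipschitz along the right action of $SO(3)$. Then
\begin{equation}\label{sup}
\|\cM_pf\|_\infty\ll_\Lambda([K:K']/p)^{1/5}.
\end{equation}
Indeed, $\cM_pf$ is $\Lambda$-Lipschitz and $K'$-invariant. If its
absolute value is $h$ at one point, it is at least $h/2$ on a set of
measure $\gg_\Lambda h^3/[K:K']$, whereas $\|\cM_pf\|_2^2\ll1/p$ by (R).

For vertices $y,y'$ at distance $i=0,1,2$ let $s_p(t;y,y')$ be,
respectively,
$$1,\qquad\frac{\sqrt p\,t}{p+1},\qquad\frac{pt^2-p-1}{p(p+1)} .$$
Then $|s_p|\le3p^{-i/2}$ for $|t|\le2$. If a vector valued $f$ is
$K_p$-invariant for $p$ in a finite set, and $m_f$ is its joint spectral
measure for these $T_p$, then
\begin{equation}\label{spherical}
\int\la f(xy),f(xy')\ran\,dx=\int\prod_ps_p(t_p;y_p,y_p')\,dm_f(t).
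\end{equation}

Let $Y_p$ consist of $o$ and its $p+1$ neighbours, and put
$Y=Y(z)=\prod_{p\le z,\,p\nmid N}Y_p$. The group $K$ acts on $\ell^2(Y)$
by permutations. Let $\cN_z$ be the algebra of bounded measurable
functions $B:X\to\End\ell^2(Y)$ with $B(xk)=k^{-1}B(x)k$ for $k\in K$.
Inequalities and functional calculus in $\cN_z$ are understood pointwise.
The entries of $B$ are admissible, since the stabilizer in $K_p$ of two
points of $Y_p$ contains a conjugate of the diagonal subgroup of
$GL_2(\mathbf Z_p)$. For $z<z'$ we write $Y(z')=Y(z)\times Y'$ and embed
$\cN_z$ in $\cN_{z'}$ by sending $B$ to the block diagonal matrix
$\bigoplus_{y\in Y'}B(xy)$.

Now fix a Hecke eigenfunction $\psi$ of degree $\nu$, and define
$$\Psi(x):\ell^2(Y)\to H_\nu,\qquad
\Psi(x)\delta_y=|Y|^{-1/2}\tilde\psi(xy).$$
For matrix valued functions we write $\la A,B\ran=\int\tr(B^*A)$, with
norm $\|\cdot\|_2$; thus $\|\Psi\|_2=1$. By (\ref{spherical}) the mean
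Gram matrix $\Gamma=\int\Psi^*\Psi$ is the tensor product of the matrices
$\Gamma_p(y,y')=s_p(\lambda_\psi(p);y,y')/(p+2)$. In particular
\begin{equation}\label{gram}
|Y|\tr\Gamma^2=\prod_{p\le z}(1+O(1/p))\ll(\log z)^{O(1)}.
\end{equation}
We use three states on $\cN_z$, all compatible with the embeddings:
$$\omega(B)=\int\tr(\Psi B\Psi^*),\qquad\bo(B)=\int\tr(\Gamma B),\qquad
\tau(B)=\frac1{|Y|}\int\tr B .$$
The first two agree on constant $B$.

Let $u_p\in\ell^2(Y_p)$ be the unit vector in the direction of
$\sum_{y\ne o}\delta_y-\lambda_\psi(p)\sqrt p\,\delta_o$. Since
$|\lambda_\psi(p)|\le2$,
\begin{equation}\label{up}
\tfrac15\le(p+1)u_p(y)^2\le1\qquad(y\ne o).
\end{equation}
Let $E_p$ be the orthogonal projection onto $u_p$ in the factor
$\ell^2(Y_p)$, and put $E_d=\prod_{p\mid d}E_p$ and
$\Pi_{z,z'}=\prod_{z<p\le z'}(1-E_p)$. The Hecke equation says that
$\Psi E_p=0$, so
\begin{equation}\label{constraint}
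\Psi\,\Pi_{z,z'}=\Psi .
\end{equation}
Throughout we assume $z\ge z_*$, where $z_*>N$ is a sufficiently large
absolute constant.

The first lemma says that compression by $\Pi_{z,z'}$ leaves few large
eigenvalues. It uses the Golden--Thompson inequality
$\tr e^{A+B}\le\tr(e^Ae^B)$ for Hermitian matrices one step at a time, in
the manner of Ahlswede and Winter \cite{aw}.

\begin{lemma}\label{compress}
Let $B\in\cN_z$ satisfy $0\le B\le1$ and $\cM_pB\le\eta$ for all $p>z$.
Put $r=1/(3\eta)$ and $B'=\Pi_{z,z'}B\,\Pi_{z,z'}$. Then
$$\log\tau(e^{rB'})\le r\prod_{z<p\le z'}\Bigl(1-\frac1{20(p+2)}\Bigr).$$
\end{lemma}

\begin{proof}
We add one prime at a time. Embedding and compressing at $p$ preserve the
hypotheses for the larger primes, and initially $\log\tau(e^{rB})\le r$.
So let $p$ be the first prime after $z$, let $B'=(1-E_p)B(1-E_p)$, and
put $Z=\tau(e^{rB})$, $Z'=\tau(e^{rB'})$. It suffices to show that
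$\log Z'\le(1-\frac1{20(p+2)})\log Z$.

Write $\mathbf B=\bigoplus_{y\in Y_p}B(xy)$ and $Uv=v\otimes u_p$, so
that $E_p=UU^*$. Let $S\in\cN_z$ be the spectral projection of $B$ for
$[0,2\eta]$, and put $\Delta=\mathbf B^{1/2}USU^*\mathbf B^{1/2}$. Since
$U^*\mathbf BU\le B+\cM_pB$, we have
$\|\Delta\|=\|SU^*\mathbf BUS\|\le3\eta$. The matrix $B'$ has the same
eigenvalues as $\mathbf B^{1/2}(1-E_p)\mathbf B^{1/2}\le\mathbf B-\Delta$.
The Golden--Thompson inequality and $e^{-t}\le1-t/2$ on $[0,1]$ give
$$\tr e^{rB'}\le\tr(e^{r\mathbf B}e^{-r\Delta})
\le\tr e^{r\mathbf B}-\frac r2\tr(e^{r\mathbf B}\Delta).$$
By (\ref{up}),
$$\tr(e^{r\mathbf B}\Delta)=\tr(SU^*\mathbf Be^{r\mathbf B}U)
\ge\tfrac15\tr\bigl(S\,\cM_p(Be^{rB})\bigr).$$
We integrate over $X$ and move the selfadjoint operator $\cM_p$ onto $S$.
From $1-S\le B/(2\eta)$ we get $\cM_pS\ge\frac12$. Hence
$$Z'\le Z-\frac{\tau(rBe^{rB})}{20(p+2)}\le Z-\frac{Z\log Z}{20(p+2)},$$
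the last step by Jensen's inequality for $t\log t$. Taking logarithms
finishes the proof.
\end{proof}

For $c,\beta\in(0,1]$ we call a Hermitian $F\in\cN_z$ a
\emph{$(c,\beta)$-witness} if
$$\|F(x)\|\le1,\quad\int F=0,\quad\bo(F^2)\le\beta,\quad
\omega(F\,\Pi_{z,z_1}F)\ge c\ \text{ for all }z_1\ge z .$$

\begin{proposition}\label{step}
For each $c\in(0,1]$ there is $\gamma(c)>0$ with the following property.
Let $F\in\cN_z$ be a $\Lambda$-Lipschitz $(c,\beta)$-witness, and let
$z'$ be sufficiently large in terms of $c,\beta,z,\Lambda$ only. Then
there is a $2\Lambda$-Lipschitz $B\in\cN_{z'}$ with $0\le B\le1$,
$$\omega(B)\ge\frac c4\qquad\text{and}\qquad
\bo\bigl(1_{[c/16,1]}(B)\bigr)\le(z')^{-\gamma(c)/(\beta\log z)}.$$
\end{proposition}

\begin{proof}
Choose $\theta>0$ with $(200\theta)^{1/20}=c/64$, and put
$z_1=(z')^\theta$, $z_2=z_1^{200}$, $\Pi=\Pi_{z,z_1}$. We sieve with the
primes in $(z,z_1]$ and apply Lemma \ref{compress} to those in
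$(z_2,z']$.

The fundamental lemma of the sieve \cite[Lemma 6.8]{fi} provides weights
$|\rho_d|\le1$, supported on squarefree $d\le z_1^{20}$ composed of
primes in $(z,z_1]$, such that $\rho_1=1$, $\sum_{d\mid n}\rho_d\ge0$ for
all $n$, and
\begin{equation}\label{sieve}
\sum_d\rho_d\prod_{p\mid d}g_p\ll\frac{\log z}{\log z_1}
\end{equation}
uniformly for all densities $g_p\in[0,1)$ with $g_p=1/p+O(p^{-3/2})$. The
$E_p$ are commuting projections, so $\sum\rho_dE_d\ge\Pi$ and
$$A:=\sum_d\rho_dFE_dF\ge F\Pi F\ge0 .$$

Write $Y(z_1)=Y(z)\times Y'$. For $y,y'\in Y'$ the $(y,y')$ block of
$FE_dF$ is $E_d(y,y')F(xy)F(xy')$. Let $f=F\Gamma^{1/2}\in\cN_z$, where
$\Gamma$ is formed on $Y(z)$. Then (\ref{spherical}) gives
$\bo(FE_dF)=\int\prod_{p\mid d}g_p(t_p)\,dm_f(t)$ with
$$g_p(t)=\sum_{y,y'\in Y_p}\Gamma_p(y,y')u_p(y)u_p(y')s_p(t;y,y').$$
The measure $m_f$ has mass $\bo(F^2)\le\beta$, and by (R) it is supported
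where all $|t_p|\le2$. There the diagonal terms of $g_p$ sum to
$1/(p+2)$. The terms at distance $1$ and $2$ contribute $O(p^{-3/2})$ and
$O(p^{-2})$. Hence (\ref{sieve}) applies, and for an absolute constant
$C$
$$\bo(A)\le\beta_1:=\frac{C\beta\log z}{\log z_1}.$$

Let $G$ be the spectral projection of the constant matrix $\int A$ for
$[0,4\beta_1/c]$, and put $B_0=GF\Pi FG$. Then
$\omega(1-G)=\bo(1-G)\le c/4$, and therefore
$$\omega(B_0)^{1/2}=\|\Psi GF\Pi\|_2\ge\|\Psi F\Pi\|_2-\|\Psi(1-G)\|_2
\ge\tfrac12\sqrt c .$$

We claim that $\cM_pB_0\le\eta:=5\beta_1/c$ for $p>z_2$. If
$E_d(y,y')\ne0$, then $y$ and $y'$ differ only at primes dividing $d$. So
each entry of $F(xy)F(xy')$ is a right translate, at primes up to $z_1$,
of a $2\Lambda$-Lipschitz admissible function with $[K:K']\ll_zd^3$. We
apply (\ref{sup}) after subtracting the mean. The matrix $(|E_d(y,y')|)$
is again a projection and has norm $1$. It follows that
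$$\Bigl\|\cM_pA(x)-\int A\Bigr\|\ll_{z,\Lambda}
\sum_{d\le z_1^{20}}(d^3/p)^{1/5}\le z_1^{-8}.$$
For large $z'$ the left side is thus at most $\beta_1/c$. Since
$\cM_pB_0\le G(\cM_pA)G$, the claim follows.

Put $B=\Pi_{z_2,z'}B_0\Pi_{z_2,z'}$. This is $2\Lambda$-Lipschitz, and
$\omega(B)=\omega(B_0)\ge c/4$ by (\ref{constraint}). Lemma
\ref{compress} and Mertens' theorem give $\log\tau(e^{rB})\le cr/32$ for
large $z'$, where $r=1/(3\eta)$. So $P=1_{[c/16,1]}(B)$ satisfies
$$\tau(P)\le e^{-cr/32}=(z')^{-c^2\theta/(480C\beta\log z)}.$$
Finally, Cauchy--Schwarz and (\ref{gram}) give
$\bo(P)\ll(\log z')^{O(1)}\tau(P)^{1/2}$. We may take
$\gamma(c)=c^2\theta/(1000C)$.
\end{proof}

The second half of the argument rests on an inequality for two matrices
of the same shape. With $|A|=(A^*A)^{1/2}$ it reads
\begin{equation}\label{trace}
|\tr(B^*A)|^2\le\tr(|A|\,|B|)\,\tr(|A^*|\,|B^*|).
\end{equation}
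This is known, see \cite{baum} and compare \cite{ay}. For the proof, take
singular value decompositions $A=\sum s_iv_iw_i^*$ and
$B=\sum s_j'v_j'w_j'^*$, and apply Cauchy--Schwarz to
$\tr(B^*A)=\sum_{i,j}s_is_j'\la v_i,v_j'\ran\la w_j',w_i\ran$.

\begin{proposition}\label{noproj}
There is $b>0$ with the following property. Let $z=(\log\nu)^{1/2}$ and
let $P\in\cN_z$ be an orthogonal projection with $\bo(P)\le z^{-b}$. Then
$\omega(P)=o(1)$ as $\nu\to\infty$, uniformly in $\psi$ and $P$.
\end{proposition}

\begin{proof}
Let $\sigma$ correspond to $\eta=\delta/16$ in Lemma \ref{density}. Put
$b=9/\sigma$ and $L=(\log\nu)^{2/\sigma}$. For large $\nu$, every prime
$p\in[L,2L]$ satisfies $p>z$ and $\bo(P)\le p^{-2}$. Put $\xi=|\Psi^*|$
and $\vartheta(n)=\la T_n\xi,\xi\ran$. As $\xi\ge0$ pointwise, we have
$\vartheta(n)\ge0$. We first show that for these primes
\begin{equation}\label{lower}
\omega(P)^2\le24\bigl(\vartheta(p)+\vartheta(p^2)\bigr).
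\end{equation}

Let $n\in\{p,p^2\}$. Since $T_n\Psi=\lambda_\psi(n)\Psi$ and $T_n$ has a
nonnegative kernel, (\ref{trace}) and Cauchy--Schwarz give
$$\lambda_\psi(n)^2\omega(P)^2=|\la T_n\Psi,\Psi P\ran|^2
\le\bigl\la T_n|\Psi|,|\Psi P|\bigr\ran\,
\bigl\la T_n\xi,(\Psi P\Psi^*)^{1/2}\bigr\ran .$$
The square root is operator monotone, so the last factor is at most
$\vartheta(n)$. In the other factor we subtract from $|\Psi|\in\cN_z$ its
mean $S=\int|\Psi|$. By (R), and since $T_n1\le3p$, this factor is at
most $3+3p\la S,|\Psi P|\ran$. Now $S^2\le\int|\Psi|^2=\Gamma$ and
$|\Psi P|=P|\Psi P|$. Hence
$$\la S,|\Psi P|\ran\le\|PS\|_2\le\bo(P)^{1/2}\le1/p .$$
Thus $\lambda_\psi(n)^2\omega(P)^2\le6\vartheta(n)$, and (\ref{lower})
follows from (\ref{half}).

It remains to show that $\vartheta(p^j)$ is small on average for $j=1,2$.
The function $\xi$ is right $K$-invariant and equals $\tilde\xi_0$, where
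$\xi_0=\xi(1)$ is an $R^\times$-invariant unit vector of
$\End H_\nu\cong\bigoplus_{\ell\le2\nu}H_\ell$. Let $O_\vp\in\End H_\nu$
correspond to $\vp\in\cB$ under a fixed equivariant isometry, and write
$\xi_0=\sum\xi_\vp O_\vp$. Then
$$\vartheta(n)=\sum_\vp|\xi_\vp|^2\lambda_\vp(n),\qquad
\sum_\vp|\xi_\vp|^2=1 .$$
The vectors $\tilde\psi(y)$, $y\in Y$, are rotations of the real function
$\psi$. By (\ref{atom}), the entries of $\Psi(1)^*O_\vp\Psi(1)$ are
$\ll|Y|^{-1}\nu^{-\delta/8}$, so its norm is $\ll\nu^{-\delta/8}$. Take a
singular value decomposition $\Psi(1)=\sum s_iv_iw_i^*$, with at most
$|Y|$ terms. Then $\xi_0=\sum s_iv_iv_i^*$. We have both
$s_i^2|\la O_\vp v_i,v_i\ran|\ll\nu^{-\delta/8}$ and
$|\la O_\vp v_i,v_i\ran|\le1$. Taking the geometric mean and summing over
$i$, we obtain
$$|\xi_\vp|^2\ll|Y|^2\nu^{-\delta/8}=\nu^{-\delta/8+o(1)},$$
because $\log|Y|\ll z$.

Consider $\sum_{p\nmid N}\vartheta(p^j)W(p/L)\log p$. By the last bound,
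the constant function and the $O(\nu^{\delta/16})$ exceptions of Lemma
\ref{density} with $V=2\nu$ contribute $\nu^{-\delta/16+o(1)}$. For any
other $\vp$ we integrate $-\widetilde W(s)L^sL_j'/L_j(s,\vp)$ over
$\re s=2$ and move the part $|\im s|\le V$ to $\re s=1-\sigma$. Higher
prime powers contribute $O(L^{1/2})$, and we find
$$\sum_{p\nmid N}\lambda_\vp(p^j)W(p/L)\log p
\ll L^{1-\sigma}\log\nu=L/\log\nu .$$
Summing (\ref{lower}) over $p\in[L,2L]$ with weight $\log p$ now gives
$\omega(P)^2\ll1/\log\nu$.
\end{proof}

\begin{proposition}\label{que}
As $\psi$ runs through Hecke eigenfunctions of degree $\nu\to\infty$, the
measures $\mu_\psi$ converge weakly to $dx$.
\end{proposition}

\begin{proof}
Suppose not. The measures $\mu_\psi$ are $R^\times$-invariant. So there
are $\ell\ge1$, a real $R^\times$-invariant $Q\in H_\ell$ with $|Q|\le1$,
and $c>0$, such that
$$\Bigl|\int_{S^2}Q\,d\mu_\psi\Bigr|\ge(2\ell+1)\sqrt c$$
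along a sequence with $\nu\to\infty$. Define a scalar function on $X$ by
$F(\alpha gk)=Q(gx_0)$, and view it in $\cN_{z_*}$ as the diagonal matrix
$(F(xy))_y$. The operator $S=\cV^*P_\ell(x\cdot x_0)\cV$ is a contraction
of $H_\nu$, and
$$\la\Psi F,S\Psi\ran=\int_{S^2}\int_{S^2}Q(x)P_\ell(x\cdot y)
\,d\mu_\psi(y)\,dx=\frac1{2\ell+1}\int_{S^2}Q\,d\mu_\psi .$$
By (\ref{constraint}) the left side equals
$\la\Psi F\,\Pi_{z_*,z_1},S\Psi\ran$ for every $z_1\ge z_*$. Hence $F$ is
a $(c,1)$-witness, with a Lipschitz constant depending only on $Q$.

We apply Proposition \ref{step} twice. Put $c'=(c/16)^2$. Fix $z$,
independently of $\psi$, so large that the proposition applies to $F$
with $z'=z$ and that $\beta=z^{-\gamma(c)/\log z_*}$ satisfies
$$\beta\le\frac c{16},\qquad\frac{\gamma(c')}{\beta\log z}\ge b .$$
Let $B\in\cN_z$ be the resulting element. Let $\chi$ be $0$ on
$[0,c/16]$, $1$ on $[c/8,1]$, and linear in between. Then
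$\omega(\chi(B))\ge c/8$ and $\bo(\chi(B))\le\beta$. Put
$$F'=\chi(B)-\int\chi(B).$$
We have $\|F'(x)\|\le1$, $\int F'=0$ and $\bo(F'^2)\le\beta$. Moreover,
by (\ref{constraint}),
$$\|\Psi F'\,\Pi_{z,z_1}\|_2\ge\omega(F')
=\omega(\chi(B))-\bo(\chi(B))\ge\frac c{16}.$$
So $F'$ is a $(c',\beta)$-witness. A Lipschitz function acts on Hermitian
matrices as a Lipschitz map for the Hilbert--Schmidt norm. The Lipschitz
constant of $F'$ is therefore bounded in terms of $Q,c,z$.

For large $\nu$ we may now apply Proposition \ref{step} to $F'$ with
$z'=(\log\nu)^{1/2}$. If $B'$ is the resulting element, then
$P=1_{[c'/16,1]}(B')$ has $\omega(P)\ge c'/8$ and $\bo(P)\le(z')^{-b}$.
This contradicts Proposition \ref{noproj}.
\end{proof}

\section{Moments}\label{moments}

It remains to translate Propositions \ref{energy} and \ref{que} into
statements about $\psi^2$. Put $\Phi=\psi\otimes\psi$ and
$w_\ell=\|\pr_\ell\Phi\|^2$. As $\Phi$ is symmetric, $w_\ell=0$ for odd
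$\ell$.

Let $\bm:H_\nu\otimes H_\nu\to L^2(S^2)$ be multiplication. The kernel of
$\bm\bm^*$ is $(2\nu+1)^2P_\nu(x\cdot y)^2$. So $\bm^*\bm$ acts on the
component $H_\ell$ by
$$a_\ell=\frac{(2\nu+1)^2}2\int_{-1}^1P_\nu(t)^2P_\ell(t)\,dt\le2\nu+1,$$
and the part of $\psi^2$ of degree $\ell$ has squared norm
$a_\ell w_\ell$. With $A_i=4^{-i}\binom{2i}i\sim(\pi i)^{-1/2}$, the
formula of Adams \cite{adams} states that
$$a_{2i}=\frac{(2\nu+1)^2}{2\nu+2i+1}\,\frac{A_i^2A_{\nu-i}}{A_{\nu+i}} .$$
Consequently, for even $\ell$ with $2\le\ell\le2\nu$,
\begin{equation}\label{al}
a_\ell\ll\frac\nu\ell\Bigl(\frac\nu{2\nu+1-\ell}\Bigr)^{1/2}.
\end{equation}
If moreover $t_\ell$ stays in a compact subset of $(-1,1)$, then by
(\ref{tl}) we have uniformly
\begin{equation}\label{alpha}
a_\ell=\alpha(t_\ell)+o(1),\qquad\alpha(t)=\frac4{\pi\sqrt{1-t^2}} .
\end{equation}

\begin{lemma}\label{tails}
For small $\eta>0$,
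$$\limsup_{\nu\to\infty}\sum_{\ell\ge1,\ |t_\ell|\ge1-\eta}a_\ell w_\ell
\ll\eta^{\delta/2}.$$
\end{lemma}

\begin{proof}
By (\ref{tl}) the sum involves only $\ell\ll\eta^{1/2}\nu$ and
$2\nu+1-\ell\ll\eta\nu$. We distinguish three ranges.

First let $\ell\le\frac12\sqrt\nu$. The function $h=h_\psi$ is the image
of $\Phi$ under the equivariant map
$\Phi\mapsto(2\nu+1)\la\Phi,e_x\otimes\overline{e_x}\ran$. Arguing as for
$\bm$, with (\ref{overlap}) and (\ref{legendre}), we see that its
component $h_\ell$ of degree $\ell$ satisfies
\begin{align*}
\|h_\ell\|_2^2&=w_\ell\frac{(2\nu+1)^2}2
\int_{-1}^1\Bigl(\frac{1+t}2\Bigr)^{2\nu}P_\ell(t)\,dt\\
&\ge w_\ell(2\nu+1)\Bigl(1-\frac{\ell(\ell+1)}{2\nu+2}\Bigr)
\ge\nu w_\ell .
\end{align*}
Thus $a_\ell w_\ell\ll\|h_\ell\|_2^2/\ell$. Averaging over caps of radius
$1/(2L)$ multiplies $h_\ell$ by at least $\frac12$ for $\ell\le2L$. Hence
$$\sum_{\ell\le2L}\|h_\ell\|_2^2\ll L^2\cC(1/L)\ll L^{1-\delta},$$
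and the terms $L\le\ell\le2L$ of this range contribute $O(L^{-\delta})$,
uniformly in $\nu$. For each fixed $\ell\ge1$ we have $h_\ell\to0$ by
Proposition \ref{que}. So the whole range contributes $o(1)$.

Next let $L\le\ell\le2L$ with $\frac12\sqrt\nu\le L\ll\eta^{1/2}\nu$. By
Markov's inequality, $\kappa_\ell$ has at least half of its mass where
$1+t\le2(1+t_\ell)\ll L^2/\nu^2$. Now $|x+y|^2=2(1+x\cdot y)$ and
$\mu_\psi$ is even, so Lemma \ref{angles} gives
$$\sum_{L\le\ell\le2L}w_\ell\le2\,\cC(O(L/\nu))\ll(L/\nu)^{1+\delta}.$$
By (\ref{al}) these terms contribute $O((L/\nu)^\delta)$.

Finally let $L\le2\nu+1-\ell\le2L$ with $1\le L\ll\eta\nu$. Here
$1-t_\ell\ll L/\nu$, and the same argument gives
$\sum w_\ell\ll(L/\nu)^{(1+\delta)/2}$. By (\ref{al}) the contribution is
$O((L/\nu)^{\delta/2})$. Summing over dyadic $L$ proves the lemma.
\end{proof}

\begin{lemma}\label{bulk}
Let $\chi$ be real, continuous and compactly supported in $(-1,1)$, and
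put $G=\bm(\chi(\bt)\Phi)$. For every continuous $f$ on $S^2$,
$$\int_{S^2}fG^2dx\longrightarrow
\int_{S^2}f\,dx\cdot\frac12\int_{-1}^1\chi(t)^2\alpha(t)\,dt .$$
\end{lemma}

\begin{proof}
The function $G$ is real and even, and it is bounded in $L^2$ by
(\ref{alpha}). We may therefore assume that $f$ is a homogeneous
polynomial of even degree $2d$.

Put $\bv=J'\times J''$ and $|\bv|^2=\sum\bv_a^2$. The components of $J'$
and $J''$ are contractions which commute up to $O(1/\nu)$, so
$|\bv|^2=1-\bt^2+O(1/\nu)$. The cross product of two tangent vectors at
$x$ is a multiple of $x$. This gives the exact identity
$x_a\bm\bv_b=x_b\bm\bv_a$. Using it twice, together with
$\|\bm\|\ll\nu^{1/2}$, we find in operator norm
\begin{align*}
x_ax_b\,\bm|\bv|^2=\sum_ix_ix_b\,\bm\bv_a\bv_i
&=\sum_ix_ix_b\,\bm\bv_i\bv_a+O(\nu^{-1/2})\\
&=\bm\bv_b\bv_a+O(\nu^{-1/2}).
\end{align*}
By iteration $f\bm|\bv|^{2d}=\bm f(\bv)+O_f(\nu^{-1/2})$, for any ordering
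of the factors in $f(\bv)$. Let $\chi_d(t)=\chi(t)(1-t^2)^{-d}$. Then
$fG=\bm f(\bv)\chi_d(\bt)\Phi+o(1)$ in $L^2$. Since $\Phi$ has only even
components, (\ref{alpha}) yields
$$\int fG^2dx=\bigl\la f(\bv)\chi_d(\bt)\Phi,(\alpha\chi)(\bt)\Phi\bigr\ran
+o(1).$$
Approximate $\chi_d$ and $\alpha\chi$ uniformly on $[-1,1]$ by
polynomials. By (\ref{symbol}) the right side is then seen to equal
$$\iint f(x\times y)\,(\chi_d\alpha\chi)(x\cdot y)
\,d\mu_\psi(x)\,d\mu_\psi(y)+o(1).$$
By Proposition \ref{que} we may replace $\mu_\psi\times\mu_\psi$ by
$dx\,dy$ in the limit. Under this measure $x\cdot y$ is uniform on
$[-1,1]$, and the direction of $x\times y$ is uniform on $S^2$ and
independent of $x\cdot y$. As $|x\times y|^2=1-(x\cdot y)^2$, the lemma
follows.
\end{proof}

We can now prove the result stated in the introduction.

\begin{proof}[Proof of the Theorem]
In Lemma \ref{bulk} take $0\le\chi\le1$ with $\chi=1$ on
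$[-1+\eta,1-\eta]$. By Lemma \ref{tails},
$$\limsup_{\nu\to\infty}\|\psi^2-1-G\|_2^2\ll\eta^{\delta/2}.$$
In particular $\|\psi\|_4$ is bounded. The functions $G$ are bounded in
$L^2$ and involve only degrees $\ell\gg_\chi\nu$, so they tend weakly to
$0$. Letting $\eta\to0$ gives the case $q=2$. Furthermore
$$\int f(1+G)^2dx\longrightarrow
\Bigl(1+\frac12\int_{-1}^1\chi^2\alpha\,dt\Bigr)\int f\,dx .$$
Since $\frac12\int_{-1}^1\alpha\,dt=2$, letting $\eta\to0$ gives
$\int f\psi^4dx\to3\int f\,dx$.

For $q=1,3$ the bound on $\|\psi\|_4$ allows us to assume that $f$ is a
polynomial, of degree $d$ say. Then $\int f\psi\,dx=0$ for $\nu>d$. The
product $f\psi$ has components only in degrees $|\ell-\nu|\le d$, where
$a_\ell w_\ell\ll\nu^{-\delta/4}$ by (\ref{al}) and (\ref{atom}). Hence
$\int f\psi^3dx=\la f\psi,\psi^2\ran\to0$. The case $q=0$ is trivial.
\end{proof}

\medskip\noindent
{\it Remark.} H\"older's inequality and the Theorem give
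$\liminf\|\psi\|_1\ge1/\sqrt3$. Thus $\|\psi\|_p\asymp1$ for all Hecke
eigenfunctions and all $1\le p\le4$.

\medskip\noindent
{\it Remark.} We do not prove Conjecture 2 for any $q\ge5$, and we give
no rate of convergence for $q=4$. Section \ref{moments} depends on the
fact that $H_\nu\otimes H_\nu$ is multiplicity free, which fails for
higher tensor powers. By Bernstein's inequality, a bounded $q$-th moment
for even $q$ implies $\|\psi\|_\infty\ll\nu^{2/q}$. The full conjecture
therefore contains the sup norm conjecture
$\|\psi\|_\infty\ll\nu^\epsilon$.

\end{document}
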